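\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\parskip=\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill\fbox{$\scriptstyle QED$}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Abn}{Abn}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Abnormal solutions of vakonomic dynamics. Generic failure of the Sard conjecture}
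\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Sard conjecture asserts that the abnormal curves of a bracket generating distribution which start at a given point reach a set of measure zero. Counterexamples were constructed recently. We prove that in high dimension the failure is the generic behaviour. For every rank $k\geq 2$ and every dimension $n\geq n_0(k)$, the distributions whose abnormal curves from a given point fill an open set contain a $C^\infty$ open and dense set. The curves emerge chaotically from a degenerate covector, and their symbolic dynamics is used as a control.
\end{abstract}

{\bf Key words:} vakonomic dynamics, abnormal curves, Sard conjecture, generic distributions, sub-riemannian geometry

{\bf AMS subject classifications:} 53C17, 58A30, 70F25, 49K15, 37D05

\section{Introduction}

A lagrangian and a nonintegrable distribution $\D$ on a manifold $Q$ give rise to two dynamics. D'Alembert's principle produces the nonholonomic one. Hamilton's principle, restricted to the curves tangent to $\D$, produces the vakonomic one, which includes sub-riemannian geometry. Cort\'es, de Le\'on, Mart\'{\i}n de Diego and Mart\'{\i}nez \cite{CLMM} placed both in a presymplectic framework and gave an algorithm to compare them. They work under a standing assumption, common to much of the subject: the abnormal solutions are left out. These are the critical points of the end-point map. They depend only on $\D$, and at them the usual derivation of the vakonomic equations breaks down (see \cite{Le} for their role in the comparison problem).

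One would like to justify this assumption by showing that, for almost all boundary conditions, there is no abnormal curve at all. This is the {\em Sard conjecture} of Zhitomirskii and Montgomery \cite[Section 10.2]{Mo}, \cite{Ag}. Strong forms of it hold in dimension three, for generic \cite{ZZ} and for analytic \cite{BFPR} distributions. It also holds in several classes of Carnot groups \cite{LMOPV}. Lerario, Rizzi and Tiberio \cite{LRT} have now disproved it with a distribution of rank two on $\R^4$, and Wang and Zelenko \cite{WZ} have given an equiregular counterexample.

These are specially constructed distributions, and they leave open the generic form of the conjecture, which would suffice for many purposes. There is evidence in its favour. Belotto da Silva, Parusi\'nski and Rifford \cite{BPR} proved it for generic distributions of corank one. Chitour, Jean and Tr\'elat \cite{CJT} proved that, in any rank and dimension, all abnormal curves of a generic distribution are of minimal order and corank one.

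We show that the generic form of the conjecture is false in every rank $k\geq2$. In fact, if $\dim Q$ is large enough in terms of $k$, then for an {\em open and dense} set of distributions the abnormal curves from a given point fill an open set (Theorem \ref{main}). Thus abnormal solutions can be avoided neither by perturbing the boundary conditions nor by perturbing the constraints.

The mechanism is as follows. In high dimension the brackets of a generic distribution are independent up to a great length. By choosing the initial covector we can therefore prescribe the leading part of the abnormal equations. We make it a horseshoe which runs very fast in the time $\log t$. Each sequence of symbols then gives an abnormal curve of finite length leaving the base point, and the symbols at smaller and smaller scales make finer and finer corrections to its end point.

Several of the ingredients have a history. Summing infinitely many binary choices to fill an interval of critical values is the idea of Kupka's example \cite{Ku}. The robust covering by a horseshoe is in the spirit of the blenders of Bonatti and D\'{\i}az \cite{BD} and of Berger's version for jets \cite{Be}. We embed a given flow in a variational problem as Ma\~n\'e did \cite{Ma}. Chaos on finite time intervals near singular extremals was found, for bounded controls, by Zelikin, Lokutsievskii and Hildebrand \cite{ZLH}.

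Section 2 describes the abnormal dynamics and states the result. In Section 3 we build the chaotic model and find it, after a blow-up, inside any distribution with enough independent brackets. Section 4 expands the solutions in terms of finitely many iterated integrals over the horseshoe. Section 5 shows that the symbols steer these integrals. In Section 6 we pass from formal to true solutions and obtain an open mapping theorem. Its rank hypothesis is achieved in Section 7 by a small perturbation away from the base point.

\section{Geometric approach to abnormal solutions}\label{S2}

Let $Q$ be a smooth $n$-dimensional manifold and $\D\subset TQ$ a smooth distribution of rank $k$, with local frame $X_0,\dots,X_{k-1}$. On $T^*Q$ we have the projection $\pi_Q$, the Liouville form $\alpha=p_A\,dq^A$, the symplectic form $\omega$ and the functions $h_i(\lambda)=\langle\lambda,X_i\rangle$. Their hamiltonian vector fields are $\vec h_i=\{h_i,\cdot\}$.

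\begin{definition}
A Lipschitz curve $\gamma$ with $\dot\gamma=\sum u_iX_i(\gamma)$ is {\bf abnormal} if it has a nowhere zero lift $\lambda$ to $T^*Q$ such that
\begin{equation}\label{abn}
\dot\lambda=\sum_i u_i\vec h_i(\lambda)\, ,\qquad h_0(\lambda)=\dots=h_{k-1}(\lambda)=0\, .
\end{equation}
The {\bf corank} of $\gamma$ is the dimension of the space of lifts satisfying (\ref{abn}). We write $\Abn(q_0)$ for the set of end points of the abnormal curves starting at $q_0$.
\end{definition}

Equations (\ref{abn}) are the vakonomic equations in which the multiplier of the lagrangian is zero. They characterize the critical points of the end-point map \cite{Mo}. We give the space of distributions the Whitney $C^\infty$ topology.

\begin{theorem}\label{main}
For every $k\geq2$ there is an integer $n_0(k)$ with the following property. Let $\dim Q\geq n_0(k)$, let $q_0\in Q$, and let $U$ be an open neighbourhood of $q_0$. Then, for every $\D$ in an open and dense set of distributions of rank $k$, there are a neighbourhood $U_0\subset U$ of $q_0$ and a nonempty open set $U_1\subset U$ such that each point of $U_0$ is joined to each point of $U_1$ by an abnormal curve contained in $U$. The same $U_0$ and $U_1$ serve for all distributions close to $\D$.
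\end{theorem}

We will use the following result in the last step of the proof.

\begin{theorem}[Chitour, Jean and Tr\'elat \cite{CJT}]\label{cjt}
For an open and dense set of distributions of rank $k\geq2$, every nonconstant abnormal curve has corank one.
\end{theorem}

Away from a singular set, (\ref{abn}) is solved by a vector field. Let $G=(\{h_i,h_j\})$. Put $c_i=h_i$ for $i<k$ and, if $k$ is even, add the function $c_k=\Pf G$. In both cases the skew matrix $(\{c_i,c_j\})$ has odd size. Let $C_i$ be $(-1)^i$ times the pfaffian obtained by deleting its $i$-th row and column. The vector $(C_i)$ lies in the kernel of the matrix. Define
\[
X_{ab}=\sum_{i<k}C_i\,\vec h_i\, ,\qquad Z=\{c_i=0\ \hbox{for all } i\}\, .
\]
If $k$ is odd, the $h_i$ are first integrals of $X_{ab}$. If $k$ is even, then $C_k=c_k$ and $X_{ab}c_j=-c_k\{c_k,c_j\}$. So $c_k$ is a first integral, and the $h_i$ are constant along the trajectories on which $c_k=0$. In either case,
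\begin{equation}\label{limit}
\hbox{a trajectory of $X_{ab}$ along which all $c_i$ tend to $0$ satisfies (\ref{abn}).}
\end{equation}

At a point of $Z$ where $C_0\neq0$, the kernel of $(\{c_i,c_j\})$ is spanned by $(C_i)$. A linear relation among the $dc_i$ would lie in this kernel and hence involve only the $dh_i$, which are independent. Therefore $Z$ is a submanifold there, and $X_{ab}$ spans the kernel of $\omega_{|Z}$.

\section{A chaotic model for the abnormal dynamics}

\subsection{A horseshoe}

For $\ep,\ep'\in\{0,1\}^{\Z}$ and $\theta\in\R$, let $d(\theta)$ be the distance from $\theta$ to $\{i\,|\,\ep_i\neq\ep_i'\}$. A function $\psi(\ep,\theta)$, continuous in $\theta$, will be called {\bf local} if it is unchanged when $\ep$ and $\theta$ are shifted by the same integer and, for some $C,c>0$,
\begin{equation}\label{local}
|\psi|\leq C\, ,\qquad |\psi(\ep,\theta)-\psi(\ep',\theta)|\leq Ce^{-c\,d(\theta)}\, .
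\end{equation}
A sequence with finite support is a {\bf word}. For functions of $\theta$, a prime denotes the derivative.

\begin{lemma}\label{horse}
There is a polynomial equation $\phi''''=f(\phi,\phi',\phi'',\phi''')$ whose vector field $V$ on $\R^4$ has solutions $\Gamma_\ep=(\phi_\ep,\dots,\phi_\ep''')$, $\ep\in\{0,1\}^\Z$, such that:
\begin{enumerate}
\item $\Gamma_\ep(\theta)$ is local;
\item along the $\Gamma_\ep$ there is an invariant, uniformly hyperbolic splitting $\R^4=E^s\oplus E^u\oplus\R V$ whose projections are local;
\item $\int_\R(\phi_\ep-\phi_0)\,d\theta\neq0$ for some word $\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the fourth order equation
\[
g=\phi''-\phi+\phi^3\, ,\qquad g''+g+(g^2+g'^2-\varrho^2)g'=0\, .
\]
The equation for $g$ has the hyperbolic limit cycle $g=\varrho\cos\theta$, over which we find the forced Duffing equation. The Melnikov function of the loop $\sqrt2\,{\rm sech}\,\theta$ is a nonzero multiple of a sine. So for small $\varrho>0$ there is a hyperbolic periodic solution with a transverse homoclinic solution \cite[Section 4.5]{GH}. Their difference tends in $L^1$ to a translate of $\sqrt2\,{\rm sech}\,\theta$ as $\varrho\to0$.

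As in the Smale--Birkhoff theorem \cite{Pa}, concatenate long segments of equal length of the periodic solution (symbol $0$) and of the homoclinic one (symbol $1$), and let $\Gamma_\ep$ be the unique shadowing solution. Rescale $\theta$ so that the segments have length one. These solutions form a hyperbolic set, which gives 1. The splitting of a hyperbolic set is H\"older continuous \cite[Section 19.1]{KH}, which gives 2. The word with a single $1$ corresponds to the homoclinic solution itself, which gives 3.
\end{proof}

Let $\GG^0_\ep(\theta,\tilde\theta)$ be the Green function of the variational equation on $E^s\oplus E^u$. It propagates the $E^s$ component forwards and the $E^u$ component backwards. Interpolating between its exponential decay and Gronwall's inequality, we get
\begin{equation}\label{green}
|\GG^0_\ep(\theta,\tilde\theta)|\leq Ce^{-c|\theta-\tilde\theta|}\, ,\qquad
|(\GG^0_\ep-\GG^0_{\ep'})(\theta,\tilde\theta)|\leq Ce^{-c|\theta-\tilde\theta|-c\,d(\theta)}\, .
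\end{equation}
The adjoint equation has the same structure. The role of $V$ is played there by the covector which annihilates $E^s\oplus E^u$ and equals $1$ on $V$.

\subsection{The model constraints}

Let $\kappa>0$ be a small parameter and $t=e^{\kappa\theta}$. Put $\mu=4$ if $k$ is odd and $\mu=5$ if $k$ is even. With $x_1=t^\mu\phi(\theta)$ and $x_{i+1}=dx_i/dt$, the equation of Lemma \ref{horse} becomes
\begin{equation}\label{xeq}
\frac{dx}{dt}=(x_2,x_3,x_4,R(t,x))\, .
\end{equation}
Here $t^{4-\mu}R$ is a polynomial in the $t^{i-\mu-1}x_i$, with coefficients rational in $\kappa$. Fix $s\geq6$ such that $t^{s-3}R$ and $t^{s-3}R^2$ are polynomials in $(t,x)$. Let $n_j$ be the dimension of the free nilpotent Lie algebra of step $j$ on $k$ generators, and set
\[
L=s+n_{s+1}\, ,\qquad n_0(k)=n_L\, ,\qquad m=2L+4\, .
\]
None of these integers depends on $\kappa$.

The model has coordinates $t,x_1,\dots,x_4,v$, pairs $(y_j,\bar y_j)$ for $1\leq j\leq\lfloor k/2\rfloor-1$, and $z,e_{s+1},\dots,e_L$. Its vector fields $Y_0,\dots,Y_{k-1}$ are those of the control system
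\[
\dot t=u_0\, ,\qquad \dot x_i=u_0x_{i+1}\quad(i\leq3)\, ,\qquad \dot e_\ell=u_0\,t^{\ell-\mu-1}x_1\, ,
\]
\begin{equation}\label{model}
\begin{array}{llll}
k\hbox{ odd:}&\dot x_4=u_1\, ,&\dot v=u_2\, ,&\dot z=t^{s-2}v(u_1-u_0R)+t^{s-2}\sum y_j\dot{\bar y}_j\, ,\\[4pt]
k\hbox{ even:}&\dot x_4=u_0v\, ,&\dot v=u_1\, ,&\dot z=-\frac12u_0t^{s-3}(v-R)^2+t^{s-2}\sum y_j\dot{\bar y}_j\, ,
\end{array}
\end{equation}
the remaining controls being the $\dot y_j$ and $\dot{\bar y}_j$. Give weight $1$ to $t,v,y_j,\bar y_j$, weight $\mu+1-i$ to $x_i$, weight $s$ to $z$ and weight $\ell$ to $e_\ell$. Then the $Y_i$ are polynomial and homogeneous of degree $-1$.

They are bracket generating at the origin. Indeed, $[Y_2,Y_1]=t^{s-2}\partial_z$ for odd $k$ and $\ad_{Y_1}^2Y_0=-t^{s-3}\partial_z$ for even $k$, and further brackets with $Y_0$ give $\partial_z$. Modulo $\partial_z$, the fields $\ad_{Y_0}^jY_1$ give all the $\partial_{x_i}$ and $\partial_{e_\ell}$ at the origin.

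Consequently the free nilpotent group $\mathbb G$ of step $L$ on $k$ generators maps to the model by a homogeneous polynomial submersion which sends its left invariant generators to the $Y_i$. Complete the components of this map to homogeneous polynomial coordinates on $\mathbb G$, rationally in $\kappa$. For $n\geq n_L$, add $n-n_L$ further coordinates of weight $L$. We obtain coordinates $q^A$ of weights $w_A$ on $\R^n=\mathbb G\times\R^{n-n_L}$, and we keep the name $Y_i$ for the generators of $\mathbb G$, regarded as vector fields on $\R^n$.

We call $t,x_i,v,y_j,\bar y_j$ the {\bf active} coordinates. The coordinates which are neither active nor equal to $z$ are {\bf passive}. The right-hand sides of the model involve only active coordinates.

\subsection{Adapted charts}

A frame $X_i$ is {\bf free} at $q_0$ if its brackets of length at most $L$ span a space of dimension $n_L$ there. For $n\geq n_L$ this is a nonempty Zariski open condition on its jet. A chart $(q^A)$ centred at $q_0$ is {\bf adapted} if every Taylor monomial of every component of $X_i-Y_i$ has weight at least $L$. The next lemma is a form of the approximation theorem of Rothschild and Stein \cite{RS}.

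\begin{lemma}\label{chart}
A frame which is free at $q_0$ has an adapted chart. Given such a chart, every nearby frame has, at every nearby point, an adapted chart close to the given one.
\end{lemma}

\begin{proof}
Let $Z_1,\dots,Z_{n_L}$ be the brackets of the $X_i$ corresponding to a homogeneous basis of the Lie algebra of $\mathbb G$. Complete them to a frame $Z_1,\dots,Z_n$ of $TQ$, and let $\psi(q)=\exp(A)(q_0)$, where $A=\sum q^jZ_j$. For $B=\sum b^jZ_j$, the vector $D\psi(q)b$ is the value at $\psi(q)$ of
\[
\sum_{l<L}\frac{(-\ad_A)^lB}{(l+1)!}+O(|q|^L)\, .
\]
Let $b(q)$ be the expression of $Y_i$ in the exponential coordinates of $\mathbb G$. In the free nilpotent algebra the sum then equals the $i$-th generator. On $Q$ it therefore equals $X_i$, up to terms containing a bracket of length greater than $L$ or one of the last $n-n_L$ coordinates. The coefficients of these terms are monomials of weight at least $L$. Since $D\psi$ is invertible, $\psi$ has the required property. The property survives the homogeneous change from exponential coordinates to the coordinates of Subsection 3.2.

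Being adapted is a condition on a finite jet of the chart, and the jet of $\psi$ depends continuously on the frame and the point. The transition between two adapted charts of one frame preserves the $Y_i$ up to terms of weight at least $L$, so it can be applied to the nearby frames too. The second assertion follows by composing the given chart with a polynomial map close to the identity.
\end{proof}

Only charts with the same germ as the one constructed in this proof will be used as given charts.

\subsection{Blow-up}

Fix an adapted chart. We will study the trajectories of $X_{ab}$ which leave the covectors
\[
\lambda_0(a)=dz+de_{s+1}+\sum_{w_A\geq s+2}a_A\,dq^A\in T^*_{q_0}Q\, ,\qquad a\in\R^{n-n_{s+1}}\, .
\]
All the $c_i$ vanish at $\lambda_0(a)$. Rescale $X_{ab}$ to a field $\sum u_i\vec h_i$ for which the coordinate $t$ is the time, and put
\[
q^A=t^{w_A}\hat q^A\, ,\qquad p_A=t^{s-w_A}\hat p_A\ \ (w_A\leq s)\, ,\qquad p_A=\hat p_A\ \ (w_A>s)\, .
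\]
With $\xi=(\hat q,\hat p)\in\R^{2n-1}$ (we omit $\hat t=1$), the equations take the form
\begin{equation}\label{blow}
\xi'=F(t,\xi)\, ,\qquad t=e^{\kappa\theta}\, .
\end{equation}
We call $\xi$ a {\bf model state} if $\hat p_z=1$, the other $\hat p_A$ with $w_A\leq s$ vanish, $y_j=\bar y_j=0$, and $v=0$ ($k$ odd) or $v=R$ ($k$ even).

\begin{lemma}\label{structure}
The map $F$ extends smoothly to a neighbourhood of the points $(0,\xi)$ with $\xi$ a model state, and $C_0\neq0$ there for $t>0$. Moreover:
\begin{enumerate}
\item $F(0,\cdot)$ does not depend on the frame. The Taylor coefficients of $F$ at these points are polynomials in $\xi$ and in the Taylor coefficients of the $X_i-Y_i$, with coefficients rational in $\kappa$.
\item $F(0,\cdot)$ is tangent to the set of model states, on which $x$ follows (\ref{xeq}).
\item After a polynomial change of the active variables and their momenta, $D_\xi F(0,\xi)$ is block triangular at model states. Its diagonal blocks are $DV$, $-DV^T-s\kappa$, and scalars $-w\kappa$ with $w$ a nonnegative integer.
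\item The $z$ component of $F$ is $-s\kappa\hat z$ plus a function vanishing to second order at these points.
\end{enumerate}
\end{lemma}

\begin{proof}
Under the conformally symplectic substitution $q^A=t^{w_A}\tilde q^A$, $p_A=t^{s-w_A}\tilde p_A$, with $t$ regarded as a constant, $t^{1-s}h_i$ becomes $\langle\tilde p,Y_i(\tilde q)\rangle$ plus $t$ times a smooth function. For $w_A>s$ we have $\tilde p_A=t^{w_A-s}\hat p_A$. So the $C_i$, $i<k$, are a common power of $t$ times smooth functions of $(t,\xi)$, whose values at $t=0$ are computed from the hamiltonians $\sum_{w_A\leq s}p_AY_iq^A$. We will see that the one corresponding to $C_0$ equals $\pm1$ at model states. The remainders $X_i-Y_i$ contribute $O(t)$ to each equation in (\ref{blow}), and $\hat p_A'=O(t)$ for $w_A>s$. This gives the extension and 1.

Consider the system at $t=0$. The momenta of the nonactive coordinates satisfy a triangular system. Its off-diagonal terms are multiples of passive momenta with $w_A\leq s$, which vanish at model states. These variables give the first scalar blocks. The nonactive positions enter the other equations only multiplied by such momenta, or in the equations for passive positions of higher weight. The momenta of the coordinates of weight one enter no other equation. These two groups give the last scalar blocks.

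It remains to examine the active variables when $p_z=1$ and the passive momenta vanish. We use the variables without hats, since the normalization only adds $-w\kappa$ to the diagonal.

{\em Odd $k$.} The only nonzero entries $G_{ij}$ with $i,j\geq1$ pair $x_4$ with $v$ and $y_j$ with $\bar y_j$, and they equal $\pm t^{s-2}$. So $C_0$ is $\pm$ a power of $t$. Put $P=(p_{x_1},p_{x_2},p_{x_3},-t^{s-2}v)$. The equations $\dot h_i=0$, $i\geq1$, together with Hamilton's equations, give
\begin{equation}\label{reduced}
\dot x_4=R\, ,\qquad \dot{\bar y}_j=0\, ,\qquad \frac d{dt}(t^{s-2}y_j)=0\, ,\qquad
\dot P_i=-P_{i-1}-P_4\frac{\partial R}{\partial x_i}\, ,
\end{equation}
where $P_0=0$. The last system is the adjoint of the linearization of (\ref{xeq}).

{\em Even $k$.} Put $P=(p_{x_1},\dots,p_{x_4})$ and use $\varphi=P_4-t^{s-3}(v-R)$ as a variable in place of $v$. The only nonzero entry in row $1$ of $G$ is $G_{10}=\varphi$. Hence $c_k=\pm\varphi\,t^{(s-2)(k-2)/2}$. Since $\{h_1,\varphi\}=-t^{s-3}$, again $C_0$ is $\pm$ a power of $t$. The conservation of $c_k$ gives a scalar block for $\varphi$. Modulo $\varphi$ we have $\dot h_i=0$, and we recover (\ref{reduced}), except that now $\dot x_4=R+t^{3-s}P_4$.

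In both cases Hamilton's equations show that the momenta of the active coordinates stay zero along model states. Finally, change linearly from $\hat x$ to $(\phi,\dots,\phi''')$, and dually for $\hat P$. As $P\cdot\delta x=t^s\hat P\cdot\delta\hat x$, the two matrix blocks are $DV$ and $-DV^T-s\kappa$. This proves 2 and 3.

For 4, each term of $\dot z$ in (\ref{model}) is a product of two factors which vanish at model states, and the remainders add $O(t^{L+1-s})$.
\end{proof}

\section{Formal solutions}\label{S4}

Let $\mathcal R$ be the algebra of functions $\psi(\kappa,\ep,\theta)$, real for real $\kappa$, such that for some $N$ the product $\kappa^N\psi$ is holomorphic in $\kappa$ on a disc around $0$ and local, with constants in (\ref{local}) independent of $\kappa$. A {\bf tower} is a system
\begin{equation}\label{tower}
\eta_i'=-\nu_i\kappa\,\eta_i+f_i\, ,\qquad f_i\in\mathcal R[\eta_1,\dots,\eta_{i-1}]\, ,\qquad 1\leq i\leq d\, ,
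\end{equation}
where the $\nu_i$ are positive integers. Our tower begins with $L-s$ variables, also denoted $\eta^{(\ell)}$, which satisfy
\begin{equation}\label{first}
(\eta^{(\ell)})'=-\ell\kappa\,\eta^{(\ell)}+\kappa\phi_\ep\, ,\qquad s<\ell\leq L\, .
\end{equation}

\begin{proposition}\label{formal}
There is a tower, depending only on $k$ and $n$, and there are vectors $\Xi_0,\dots,\Xi_{m-1}$, polynomial over $\mathcal R$ in $\eta$, in $a$ and in finitely many Taylor coefficients of the $X_i-Y_i$, with the following properties.
\begin{enumerate}
\item Along every solution $\eta$ of (\ref{tower}), $\Xi=\sum_{j<m}t^j\Xi_j$ satisfies
\[
\Xi'=F(t,\Xi)-t^m\mathcal E(t,\Xi_0,\dots,\Xi_{m-1})\, ,
\]
where $\mathcal E$ is smooth for bounded $\Xi_j$ and small $t$.
\item $\Xi_0$ is a model state. Its active components do not depend on $\eta$, its $\hat e_\ell$ component is $\eta^{(\ell)}$, and its momenta with $w_A>s$ are those of $\lambda_0(a)$.
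\item The $z$ components of $\Xi_0$ and $\Xi_1$ vanish.
\end{enumerate}
\end{proposition}

\begin{proof}
In $\Xi_0$ let $\hat x$ be given by $\Gamma_\ep$ and put $\hat z=0$. The equations of the passive positions form a tower, in which we list (\ref{first}) first. This defines $\Xi_0$.

The coefficient of $t^j$, $j\geq1$, in (\ref{blow}) gives
\[
\Xi_j'=\big(D_\xi F(0,\Xi_0)-j\kappa\big)\Xi_j+\hbox{known terms}\, .
\]
Treat $a$ and the Taylor coefficients as indeterminates, and solve for the coefficient of each monomial in them, one diagonal block after another. By Lemma \ref{structure}, the sources belong to $\mathcal R[\eta]$. Split each matrix block into its neutral and hyperbolic parts. There are then two kinds of equation.

The first is scalar: $\psi'=-w\kappa\psi+g$, with $w\geq j\geq 1$ and $g\in\mathcal R[\eta]$. If $g=0$ we take $\psi=0$. Otherwise we add $\psi$ to the tower as a new variable.

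The second is $\psi'=(DV-w\kappa)\psi+g$, with $g$ valued in $E^s\oplus E^u$, or its adjoint analogue. It needs no new variable. Order the monomials in $\eta$ lexicographically, the last variable being the most significant. The derivative of a monomial $\eta^I$ is $-w_I\kappa\,\eta^I$ plus lower monomials, for an integer $w_I$. If $g_I\eta^I$ is the leading term of $g$, put
\[
\psi_I(\theta)=\int_\R e^{-(w-w_I)\kappa(\theta-\tilde\theta)}\,\GG^0_\ep(\theta,\tilde\theta)\,g_I(\tilde\theta)\,d\tilde\theta\, .
\]
By (\ref{green}), the components of $\psi_I$ belong to $\mathcal R$, on a smaller disc if necessary. Subtracting $\psi_I\eta^I$ leaves an equation of the same kind whose source has a lower leading monomial. The lexicographic order is a well ordering, so the process ends.

Taylor's formula now gives 1. Assertion 3 follows from part 4 of Lemma \ref{structure}, since the source for the $z$ component of $\Xi_1$ is zero.
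\end{proof}

\section{Symbolic dynamics as a control}\label{S5}

The variables of the tower may satisfy relations which we do not know. We show that the symbols nevertheless steer them freely on an invariant submanifold. In this section the positive constants $C,c,N$ may change from line to line, but they do not depend on $\kappa$ or on the sequences.

\subsection{Holonomies and scattering maps}

We use the holonomies of a cocycle over a hyperbolic base (compare \cite{BV}) and the associated scattering maps (compare \cite{DLS}).

Assign positive degrees to the $\eta_i$, inductively, so that $\deg f_i<\deg\eta_i$. The maps
\[
\eta_i\longmapsto\rho_i\eta_i+\hbox{(polynomial of lower degree in $\eta_1,\dots,\eta_{i-1}$)}\, ,\qquad\rho_i\neq0\, ,
\]
form a finite dimensional group. We represent it faithfully by triangular matrices, acting on the dual of the space of polynomials of degree at most $\max\deg\eta_i$. The evolution maps $T_\ep(\theta,\tilde\theta)$ of (\ref{tower}) belong to this group. They solve a triangular linear equation whose diagonal entries are integer multiples of $\kappa$ and whose other entries are in $\mathcal R$. Hence, for small complex $\kappa\ne0$,
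\begin{equation}\label{growth}
|T_\ep(\theta,\tilde\theta)|\leq C|\kappa|^{-N}(1+|\theta-\tilde\theta|)^Ne^{C|\kappa||\theta-\tilde\theta|}\, .
\end{equation}

If $\ep$ and $\ep'$ agree near $\pm\infty$, define
\[
H^\pm_{\ep',\ep}(\theta)=\lim_{\tilde\theta\to\pm\infty}T_{\ep'}(\theta,\tilde\theta)\,T_\ep(\tilde\theta,\theta)\, .
\]
Differentiate the product with respect to $\tilde\theta$ and use (\ref{local}) and (\ref{growth}). This shows that the limit exists, on a punctured disc of values of $\kappa$ which does not depend on the sequences, and that for $\Delta\geq0$
\begin{equation}\label{hol}
|H^+_{\ep',\ep}(\theta)-\Id|\leq C|\kappa|^{-N}e^{-c\Delta}\quad\hbox{if $\ep=\ep'$ on $(\theta-\Delta,\infty)$.}
\end{equation}
The symmetric estimate holds for $H^-$. The map $H^\pm_{\ep',\ep}$ sends solutions of (\ref{tower}) over $\ep$ to solutions over $\ep'$, and $H^\pm_{\ep'',\ep'}H^\pm_{\ep',\ep}=H^\pm_{\ep'',\ep}$.

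For a word $\ep$, the {\bf scattering map} is $S_\ep=H^+_{0,\ep}H^-_{\ep,0}$. It acts on the solutions over the zero sequence, which we identify with $\R^d$ through their value at $\theta=0$. It is unipotent and meromorphic in $\kappa$. If $M=T_0(1,0)$, the word $\ep$ translated by an integer $\theta$ has scattering map $M^{-\theta}S_\ep M^\theta$.

Suppose that $\ep=\ep'+\ep''$, where $\ep'$ is supported to the left of $\theta-\Delta$ and $\ep''$ to the right of $\theta+\Delta$. Then
\begin{equation}\label{concat}
S_\ep=S_{\ep''}\,\big(H^-_{0,\ep''}H^+_{\ep'',\ep}H^-_{\ep,\ep'}H^+_{\ep',0}\big)\,S_{\ep'}\, ,
\end{equation}
and (\ref{hol}) applies at time $\theta$ to each of the four middle factors.

Let $\mathfrak h$ be the real Lie algebra generated by all the $\log S_\ep$, for a fixed real $\kappa$, and let $\HH=\exp\mathfrak h$. This group is normalized by $M$. Among the iterated brackets of the $\log S_\ep$, choose a maximal family which is independent over the field of meromorphic germs in $\kappa$. It involves finitely many words $\ep^{[1]},\dots,\ep^{[p]}$. One of its maximal minors is at least $c|\kappa|^N$ in modulus. All the minors of larger size formed with any further bracket vanish identically on the punctured disc. Therefore:
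\begin{equation}\label{basis}
\begin{array}{l}
\hbox{for all small $\kappa>0$ this family is a basis of $\mathfrak h$, and the}\\
\hbox{coordinates of any $\sigma\in\mathfrak h$ in it are at most $C\kappa^{-N}|\sigma|$.}
\end{array}
\end{equation}

\subsection{The covering property}

Let $\kappa=1/K$ with $K$ a large integer. Choose an integer $\theta_0$ and put
\[
\theta_i=\theta_0-iK\, ,\qquad t_i=e^{\kappa\theta_i}=t_0e^{-i}\, .
\]
A {\bf block} is a word supported in $[-K+c_0K,-c_0K]$, where $c_0>0$ is a small constant, independent of $K$, to be fixed below. From blocks $b_0,b_1,\dots$ we form a sequence $\ep$ by translating $b_i$ by $\theta_i$. Thus the blocks are listed towards the past. Let $\ep^i$ be the word formed by $b_0,\dots,b_{i-1}$.

To a solution $\eta$ of (\ref{tower}) over $\ep$ we associate the points
\[
\zeta_i=\big(H^-_{0,\ep^i}H^+_{\ep^i,\ep}\,\eta\big)(\theta_i)=\big(S_{\ep^i}^{-1}H^+_{0,\ep}\,\eta\big)(\theta_i)\in\R^d\, .
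\]
By (\ref{hol}), $\zeta_i$ and $\eta(\theta_i)$ are related by a polynomial map close to the identity. The second expression shows that $\zeta_i=B_i(\zeta_{i+1})$, where $B_i$ depends only on $b_0,\dots,b_i$. Moving the origin of time to $\theta_i$ and using (\ref{concat}), we find
\begin{equation}\label{Bi}
B_i=E_i\,S_{b_i}M^K\, ,\qquad E_i\in\HH\, ,\qquad |E_i-\Id|\leq Ce^{-cK}\, .
\end{equation}

\begin{proposition}\label{cover}
For a suitable $c_0$ and all large $K$ there are an immersed submanifold $\OO\subset\R^d$ preserved by all the $B_i$, a relatively compact open subset $\NN\subset\OO$ and a nonempty compact set $\NN'\subset\NN$ such that:
\begin{enumerate}
\item Given $b_0,\dots,b_{i-1}$ and $\zeta\in\NN$, there is a block $b_i$ with $B_i^{-1}(\zeta)\in\NN'$.
\item There is a set $I$ of coordinates, containing all the $\eta^{(\ell)}$, onto which every $T_\zeta\OO$ projects isomorphically. In these coordinates the restriction of $DB_i$ to $T\OO$ is lower triangular, with diagonal $(e^{-\nu_j})_{j\in I}$.
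\end{enumerate}
\end{proposition}

\begin{proof}
We lift the problem to a group which does not depend on $\kappa$. In that group the positions of the words inside a block serve as almost continuous controls.

{\bf Step 1: the lift.} The eigenvalues of $Y=\kappa^{-1}\log M$ are integers independent of $\kappa$. So $\chi(-\ad Y)=0$ for a nonzero real polynomial $\chi$ independent of $\kappa$. Moreover $\ad Y$ preserves $\mathfrak h$, being a polynomial in $\Ad M$.

Let $\mathfrak f$ be the free nilpotent Lie algebra on the vector space $(\R[X]/\chi)^p$, with step equal to the size of our matrices, and let $\FF$ be its group. Denote by $\sigma_1,\dots,\sigma_p$ the standard generators of this $\R[X]$-module. Multiplication by $e^{\tau X}$ extends to an automorphism $\delta_\tau$ of $\mathfrak f$ and of $\FF$. The assignment
\[
X^j\sigma_r\longmapsto(-\ad Y)^j\log S_{\ep^{[r]}}
\]
defines a homomorphism $\pi:\FF\to\HH$ with $\pi(\delta_{\kappa\theta}g)=M^{-\theta}\pi(g)M^\theta$. By (\ref{basis}), $\pi$ is onto, and an element of $\HH$ within $Ce^{-cK}$ of the identity is the image of an element of size $O(\kappa)$.

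{\bf Step 2: timing.} Put $g_r(\tau)=\exp(\delta_\tau\sigma_r)$. Let $\mathfrak i$ be the ideal generated by all the $g_r^{-1}\,dg_r/d\tau$, and $\FF_0=\exp\mathfrak i$. The automorphisms $\delta_\tau$ preserve $\mathfrak i$ and act trivially on $\mathfrak f/\mathfrak i$. As in Krener's argument \cite{Kr}, choose a product
\[
\Pi(\tau)=g_{r_1}(\tau_1)\cdots g_{r_l}(\tau_l)
\]
whose differential attains the greatest rank among all such products. By analyticity, it attains it at some $\tau^*$ with $0>\tau_1^*>\dots>\tau_l^*>-1$. Let $\Pi^*=\Pi(\tau^*)$, and let $\mathfrak v$ be the image of $d\Pi\,\Pi^{-1}$ at $\tau^*$.

We claim that $\mathfrak v=\mathfrak i$. Clearly $d\Pi\,\Pi^{-1}$ takes values in $\mathfrak i$. Multiplying $\Pi$ on the left by further factors cannot raise the rank. Hence $\mathfrak v$ contains $\Ad_{g^{-1}}(g_r^{-1}dg_r/d\tau)$ for every product $g$ of such factors. The span of these vectors is invariant under each $\Ad g_r(\tau)^{-1}$. By nilpotency it is invariant under each $\ad(\delta_\tau\sigma_r)$. The $\delta_\tau\sigma_r$ generate $\mathfrak f$, so this span is an ideal, and the claim follows.

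Thus there is an open ball $\mathcal B$ around the identity of $\FF_0$ such that every $g\in\mathcal B$ equals $\Pi(\tau)(\Pi^*)^{-1}$ for some $\tau$ close to $\tau^*$. We fix $c_0$ so that $0,\tau_1,\dots,\tau_l,-1$ are separated by more than $3c_0$ for these $\tau$.

{\bf Step 3: the orbit.} The triangular map $B_*=\pi(\Pi^*)M^K$ has diagonal $(e^{-\nu_j})$, so it has a unique fixed point $\zeta^*$. Let $\OO=\HH\zeta^*$. Since $B_*$ normalizes $\HH$, it preserves $\OO$, and by (\ref{Bi}) so does every $B_i$.

Conjugation by $B_*$ lifts to the automorphism $\mathcal A=\Ad\Pi^*\circ\delta_{-1}$, which does not depend on $\kappa$. Let $\mathfrak s\subset\mathfrak f$ be its generalized eigenspace for the eigenvalue $1$. Since $\mathcal A$ is unipotent on $\mathfrak f/\mathfrak i$, we have $\mathfrak f=\mathfrak i+\mathfrak s$. Evaluation of the vector fields $\pi(\cdot)$ at $\zeta^*$ intertwines $\mathcal A$ with $DB_*(\zeta^*)$, and $1$ is not an eigenvalue of the latter. So $\pi(\mathfrak s)$ vanishes at $\zeta^*$.

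This has two consequences. The map $g\mapsto\pi(g)\zeta^*$ is a submersion from $\FF_0$ to $\OO$. And for $g\in\FF$ of size $O(\kappa)$, there is $g_0\in\FF_0$ of size $O(\kappa)$ with $\pi(g)\zeta^*=\pi(g_0)\zeta^*$. Let $\NN$ be the image of $\mathcal B$, and $\NN'$ the image of the closed ball of half its radius.

{\bf Step 4: covering.} Let $\zeta=\pi(g)\zeta^*$ with $g\in\mathcal B$, and choose $\tau$ with $\Pi(\tau)=g\Pi^*$. Round each $\tau_j$ to $\tilde\tau_j\in\kappa\Z$. Let $b_i$ be the sum of the words $\ep^{[r_j]}$ translated by $K\tilde\tau_j$. For large $K$ this is a block, and its words are at least $2c_0K$ apart. By (\ref{concat}) and (\ref{Bi}), $B_i$ equals $\pi(\Pi(\tilde\tau))M^K$ up to a left factor in $\HH$ within $Ce^{-cK}$ of the identity. Here we have moved the error factors to the left, which by (\ref{growth}) costs only powers of $\kappa^{-1}$. By Step 1, and since $\tilde\tau-\tau=O(\kappa)$,
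\[
B_i=\pi(gg_1)B_*\, ,\qquad g_1\in\FF\hbox{ of size }O(\kappa)\, .
\]
Therefore $B_i^{-1}\zeta=\pi(\mathcal A^{-1}g_1^{-1})\zeta^*$, which lies in $\NN'$ for large $K$ by Step 3. This proves 1.

{\bf Step 5: coordinates.} Let $I$ be the set of indices $j$ such that some vector of $T_\zeta\OO$ has its first nonzero entry in position $j$. The differentials of the elements of $\HH$ are lower triangular, so $I$ does not depend on $\zeta$. The echelon form of $T_\zeta\OO$ gives the isomorphism and the triangular form in 2.

By (\ref{first}), $S_\ep$ translates $\eta^{(\ell)}$ by $\kappa\int e^{\ell\kappa\theta}(\phi_\ep-\phi_0)\,d\theta$. For the word in part 3 of Lemma \ref{horse} and small $\kappa$, none of these numbers is zero. Translating the word by $\theta$ multiplies the $\ell$-th one by $e^{\ell\kappa\theta}$. By Vandermonde's determinant, $T_\zeta\OO$ projects onto the space of the $\eta^{(\ell)}$. These are the first coordinates, so they belong to $I$.
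\end{proof}

\section{An open mapping theorem for abnormal solutions}

We now fix $K$ so large that the preceding results hold and that $c>2(m+s)\kappa$ for the rates $c$ in (\ref{green}), in (\ref{hol}) and in the local functions which occur in Proposition \ref{formal}. This choice does not involve the distribution. From here on, constants may depend on $K$.

Fix a frame in an adapted chart, on a closed ball. All estimates are uniform over the nearby frames on this ball for which the chart is still adapted.

\subsection{True solutions}

A {\bf datum} of depth $j\leq\infty$ consists of blocks $(b_i)_{i<j}$, points $(\zeta_i)_{i\leq j}$ of $\NN$ with $\zeta_i=B_i(\zeta_{i+1})$, and a parameter $a$ with $|a|<1$. For finite $j$ and fixed blocks, the data are parametrized by an open set of pairs $(\zeta_j,a)$.

A datum determines a sequence $\ep$ and a solution $\eta$ of the tower. On $[\theta_j,\theta_0]$ this solution is bounded, independently of the datum and of $\theta_0$. Its first and second derivatives with respect to $\zeta_j$ are bounded too, because the linearized tower is triangular with negative constant diagonal and bounded coefficients.

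Let $A^0$ be the block diagonal part of $D_\xi F(0,\Xi_0)$. Let $\GG_\ep$ be its Green function, in which the scalar blocks and the neutral directions are propagated forwards. It is bounded for $\tilde\theta\leq\theta$ and decays exponentially for $\tilde\theta>\theta$. Hence it acts with uniformly bounded norm on the spaces with norms
\[
\|r\|_\beta=\sup_{[\theta_j,\theta_0]}t^{-\beta}|r|\, ,\qquad 1\leq\beta\leq m\, .
\]
The curve $\xi=\Xi+r$ solves (\ref{blow}) on $[\theta_j,\theta_0]$ provided that
\begin{equation}\label{fixed}
r(\theta)=\int_{\theta_j}^{\theta_0}\GG_\ep(\theta,\tilde\theta)\Big[F(t,\Xi+r)-F(t,\Xi)-A^0r+t^m\mathcal E\Big](\tilde\theta)\,d\tilde\theta\, .
\end{equation}
Weight the blocks by suitable constants in the norm $|\cdot|$. This makes the strictly triangular matrix $D_\xi F(0,\Xi_0)-A^0$ as small as we like, without changing the norm of $\GG_\ep$. Then fix $t_0$ small. The right-hand side of (\ref{fixed}) is now a contraction on $\{|r|\leq t\}$, with constant $1/2$ in all the norms $\|\cdot\|_\beta$. Its fixed point satisfies $|r|\leq Ct^m$.

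We call $P=\xi(\theta_0)$ the {\bf output} of the datum. For infinite depth, $\xi$ is bounded and the corresponding trajectory $\lambda(t)$ of $X_{ab}$ tends to $\lambda_0(a)$ as $t\to0$. Its controls are bounded. By (\ref{limit}), it lies in $Z$ and projects to an abnormal curve starting at $q_0$.

For finite depth, $r$ depends smoothly on $(\zeta_j,a)$. At fixed $r$, the derivatives of the bracket in (\ref{fixed}) with respect to $(\eta,a)$ are $O(|r|+t^m)=O(t^m)$. Thus, for $0\leq\beta\leq m-1$,
\begin{equation}\label{deriv}
|\delta\eta|+|\delta a|\leq Ct^{-\beta}\quad\Longrightarrow\quad|\delta r|\leq Ct^{m-\beta}\, .
\end{equation}
Differentiating once more shows that $(\zeta_j,a)\mapsto P$ is bounded in $C^2$, uniformly in $j$ and in the blocks.

\begin{lemma}\label{deep}
Let a datum of depth $j$ be extended to one of greater, possibly infinite, depth. Then the output changes by at most $Ct_j^{m-1}$.
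\end{lemma}

\begin{proof}
The two sequences agree on $(\theta_j,\infty)$, and the two solutions of the tower are related by $H^+$. Put $E(\theta)=e^{-c(\theta-\theta_j)}$. By (\ref{local}) and (\ref{hol}), the local functions and the solutions $\eta$ differ by $O(E)$ on $[\theta_j,\theta_0]$. By (\ref{green}), the difference of the Green functions obeys the bound of $\GG_\ep$ multiplied by $C(E(\theta)+E(\tilde\theta))$. The function $t^mE$ and its integral over $[\theta_j,\theta_0]$ are $O(t_j^m)$. The part of the integral (\ref{fixed}) over $\tilde\theta<\theta_j$ is also $O(t_j^m)$. So the correction $r$ of the extended datum satisfies the equation of the original one with an error $O(t_j^m)$. The norm $\|\cdot\|_1$ of this error is $O(t_j^{m-1})$, and the contraction property gives the result.
\end{proof}

\subsection{Slow variations}

For each datum and each $\ell$ with $s<\ell\leq L$, we construct vectors $v_i\in T_{\zeta_i}\OO$ such that
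\begin{equation}\label{slow}
v_i=DB_i\,v_{i+1}\, ,\qquad d\eta^{(\ell')}(v_i)=\delta_{\ell\ell'}\,t_i^{-\ell}\, ,\qquad |v_i|\leq Ct_i^{-\ell-1/2}\, .
\end{equation}
Use the coordinates $I$ of Proposition \ref{cover}. The components $\eta^{(\ell')}$ are prescribed, and they satisfy the recursion by (\ref{first}). Each further component solves a scalar recursion $\rho_i=e^{-\nu}\rho_{i+1}+g_i$, where $|g_i|\leq Ct_i^{-\ell-1/2}$ by induction. If $\nu\leq\ell$, take the solution with $\rho_0=0$. If $\nu>\ell$, take $\rho_i=\sum_{i\leq l<j}e^{-\nu(l-i)}g_l$. In both cases a geometric series gives the bound in (\ref{slow}).

These vectors correspond to a solution $\delta\eta$ of the linearized tower with
\[
|\delta\eta|\leq Ct^{-\ell-1/2}\, ,\qquad\delta\eta^{(\ell')}=\delta_{\ell\ell'}\,t^{-\ell}\, .
\]
By (\ref{deriv}), the linearization of (\ref{fixed}) gives a solution of the variational equation of (\ref{blow}),
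\begin{equation}\label{Jl}
J_\ell=D_\eta\Xi\cdot\delta\eta+O(t^{m-\ell-1/2})\, .
\end{equation}
In the same way, varying $a$ gives solutions $J^A=\partial\Xi/\partial a_A+O(t^m)$. For finite depth, $J_\ell(\theta_0)$ and $J^A(\theta_0)$ are the derivatives of the output along $v_j$ and $\partial/\partial a_A$. For infinite depth, the same linear equations serve as their definition.

Suppose that a sequence of data converges to a datum of infinite depth. By this we mean that the depths tend to infinity, each block is eventually that of the limit, and each $\zeta_i$ and $a$ converge. We allow the frames to vary and converge as well. Then
\begin{equation}\label{conv}
P\, ,\quad J_\ell(\theta_0)\quad\hbox{and}\quad J^A(\theta_0)\quad\hbox{converge to their values for the limit.}
\end{equation}
Indeed, $\eta$, $\Xi$ and $\GG_\ep$ converge locally uniformly. Dominated convergence applies to the series defining the $v_i$, and to each Picard iterate of (\ref{fixed}) and of its linearization. The iterates converge at a uniform geometric rate.

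By Proposition \ref{cover}, there is a datum of infinite depth with $a=0$ and all $\zeta_i\in\NN'$. We fix it as the {\bf reference datum}. Let $P^*$ be its output and $\JJ$ the span of its fields $J_\ell$ and $J^A$.

\begin{proposition}\label{open}
Let $\Phi$ be a smooth map from a neighbourhood of $P^*$ to $\R^e$ whose differential maps $\JJ(\theta_0)$ onto $\R^e$. Then there is a neighbourhood $\Omega$ of $\Phi(P^*)$ such that each $y\in\Omega$ equals $\Phi(P)$ for the output $P$ of a datum of infinite depth. This remains true, with the same $\Omega$, after small perturbations of the frame and of $\Phi$.
\end{proposition}

\begin{proof}
Let $j_0$ be large. Consider data of finite depth $j\geq j_0$ whose first $j_0$ blocks are those of the reference datum, and whose $\zeta_0,\dots,\zeta_{j_0}$ and $a$ are within $t_{j_0}$ of the reference values. By (\ref{conv}) and (\ref{slow}), the differential of $(\zeta_j,a)\mapsto\Phi(P)$ has a right inverse of norm at most $Ct_j^{-L-1/2}$. Here $C$ does not depend on $j_0$, provided that $j_0$ is large and the perturbations are small.

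We construct such data, for $j=j_0,j_0+1,\dots$, satisfying
\begin{equation}\label{newton}
|\Phi(P)-y|\leq t_j^{2L+2}\, .
\end{equation}
For $j=j_0$ we truncate the reference datum. Since $m-1=2L+3$, Lemma \ref{deep} gives (\ref{newton}) whenever $|y-\Phi(P^*)|<t_{j_0}^{2L+2}/2$ and the perturbations are small enough.

Given the datum of depth $j$, use Proposition \ref{cover} to add a block with $\zeta_{j+1}\in\NN'$. By Lemma \ref{deep}, the error is now at most $2t_j^{2L+2}$. Perform one Newton step in $(\zeta_{j+1},a)$, moving $\zeta_{j+1}$ along a geodesic of $\OO$. The step has length at most $Ct_j^{L+3/2}$. By the uniform $C^2$ bound, the new error is at most $Ct_j^{2L+3}\leq t_{j+1}^{2L+2}$.

This step moves $a$ and every $\zeta_i$, $i\leq j+1$, along paths of length at most $Ct_j^{L+3/2}$. For large $j_0$, the sum of these lengths over $j\geq j_0$ is less than $t_{j_0}$ and less than half the distance in $\OO$ from $\NN'$ to $\OO\setminus\NN$. So the construction never leaves the class of data under consideration, and the data converge to one of infinite depth. By (\ref{conv}) and (\ref{newton}), its output satisfies $\Phi(P)=y$.
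\end{proof}

Let $\lambda^*(t)$ be the trajectory of the reference datum. We regard the elements of $\JJ$ as vector fields along $\lambda^*$, tangent to the level sets of $t$.

\begin{proposition}\label{space}
The space $\JJ$ has dimension $n$, its elements are tangent to $Z$, and $\alpha(J_{s+1})$ tends to $1$ as $t\to0$.
\end{proposition}

\begin{proof}
By (\ref{Jl}) and part 2 of Proposition \ref{formal},
\[
de_{\ell'}(J_\ell)=t^{\ell'}\big(\delta_{\ell\ell'}t^{-\ell}+O(t^{1/2-\ell})\big)\longrightarrow\delta_{\ell\ell'}\qquad\hbox{for }\ell'\geq\ell\, .
\]
Also $de_{\ell'}(J^A)\to0$, and $dp_B(J^A)\to\delta^A_B$ for $w_B\geq s+2$. So these fields are independent, and their number is $(L-s)+(n-n_{s+1})=n$.

If some $dc_i$ did not vanish on $\JJ(\theta_0)$, Proposition \ref{open} applied to $\Phi=c_i$ would give a datum of infinite depth whose trajectory is not in $Z$. This is impossible. Since $Z$ is invariant, the fields are tangent to $Z$ at all times.

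For the last assertion, write $\alpha(J_{s+1})=\sum p_A\,\delta q^A$ and $\rho=t^{-s-3/2}$. By (\ref{Jl}) and Proposition \ref{formal}, we always have $\delta q^A=O(t^{w_A}\rho)$. For active coordinates we have the better bounds $\delta q^A=O(t^{w_A+1}\rho)$ and $p_A=O(t^{s+1-w_A})$. Moreover $\delta z=O(t^{s+2}\rho)$.

For a nonactive coordinate, Hamilton's equations read
\[
\dot p_A=\sum_BO(t^{w_B-w_A-1})\,p_B+O(t^{L-w_A})\, ,
\]
where $B$ runs over the passive coordinates with $w_B>w_A$, other than the $e_\ell$. Descending induction on the weight gives $p_A(t)-p_A(0)=O(t^{s+2-w_A})$ for $w_A\leq s+1$.

It follows that every term $p_A\,\delta q^A$, except that of $e_{s+1}$, is $O(t^{s+2}\rho)=O(t^{1/2})$. The term of $e_{s+1}$ is $(1+O(t))\,de_{s+1}(J_{s+1})$, which tends to $1$.
\end{proof}

\begin{remark}
{\rm The form $\alpha$ vanishes on every smooth family of abnormal lifts issuing from $T^*_{q_0}Q$. This is why such a family reaches only a null set. The field $J_{s+1}$ is tangent to no such family: it is realized only by changing the symbols.}
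\end{remark}

\section{Generic constraints: failure of the Sard property}

Extend $\lambda^*$ to an interval $[t_0,\bar t\,]$, $\bar t>t_0$, on which $C_0\neq0$ and $t$ is still a valid time. Let $\gamma=\pi_Q\circ\lambda^*$.

By a {\bf Jacobi field} we mean a solution of the variational equation along $\lambda^*$ which is tangent to $Z$ and to the level sets of $t$. By Section \ref{S2}, the Jacobi fields form a symplectic vector space. They include $\JJ$ and the Euler field $\mathbf E=p_A\,\partial/\partial p_A$. Each of them satisfies, in canonical coordinates,
\begin{equation}\label{jacobi}
\dot J=\sum_iu_i\,D\vec h_i\,J+\sum_i\delta u_i\,\vec h_i\, ,\qquad dh_i(J)=0\, ,
\end{equation}
for some functions $\delta u_i$. In particular $\omega(J,\tilde J)$ and $\alpha(J)=\pm\omega(\mathbf E,J)$ are constant. The next lemma is a perturbation argument of the kind introduced by Franks \cite{Fr}.

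\begin{lemma}\label{franks}
Suppose that every subarc of $\gamma$ has corank one. There is an arbitrarily small perturbation of the frame, supported in $\{t_0<t<\bar t\,\}$ and preserving $\lambda^*$, after which the map
\[
\Lambda:\JJ\longrightarrow\ker dt\subset T_{\gamma(\bar t)}Q\, ,\qquad \Lambda(J)=T\pi_Q\,J(\bar t)\, ,
\]
is onto.
\end{lemma}

\begin{proof}
Such a perturbation does not change $\JJ$ for $t\leq t_0$. We show that, if $\Lambda$ is not onto, its rank can be raised without changing the $1$-jet of the frame along $\gamma$. Coranks depend only on this jet, so the step can then be repeated.

First, if $T\pi_QJ=0$ on an interval, then $J$ is a multiple of $\mathbf E$. Indeed, projecting (\ref{jacobi}) gives $\delta u_i=0$ there. So the vertical field $J$, regarded as a curve of covectors, satisfies (\ref{abn}), and the corank is one.

Suppose that $\Lambda$ has rank less than $n-1$. Since $\dim\JJ=n$, its kernel contains a field $J\notin\R\mathbf E$. Let $\vartheta\neq0$ be a covector at $\gamma(\bar t)$ which annihilates $\dot\gamma$ and the image of $\Lambda$. There is a Jacobi field $\tilde J$ with
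\[
\omega(\tilde J(\bar t),\cdot)=\vartheta\circ T\pi_Q\quad\hbox{on }T_{\lambda^*(\bar t)}Z\, .
\]

We claim that $\tilde J\notin\R\mathbf E$. The restriction of $\pi_Q$ to $Z$ is a submersion. This is clear for odd $k$. For even $k$ it holds because $C_0\neq0$ forces the pfaffian to have nonzero differential at $G$, while the $[X_i,X_j]$, $i<j$, are independent modulo $\D$ near $q_0$. Hence, if $\tilde J\in\R\mathbf E$, then $\vartheta$ is a nonzero multiple of $\lambda^*(\bar t)$. But then $\alpha$ vanishes on $\JJ$, contrary to Proposition \ref{space}.

So there is a time in $(t_0,\bar t)$ at which both $T\pi_QJ$ and $T\pi_Q\tilde J$ are nonzero. Since $\gamma$ is a graph over $t$, there is a function $g$ vanishing on $\gamma$ whose differential is nonzero on these two vectors. Choose a vector field $X$, supported near the corresponding point of $\gamma$, such that
\[
\int u_0\,\langle\lambda^*,X\rangle\,dg(T\pi_QJ)\,dg(T\pi_Q\tilde J)\,dt\neq0\, .
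\]

Replace $X_0$ by $X_0+\varsigma g^2X$, with $\varsigma$ small. The curve $\lambda^*$ still satisfies (\ref{abn}) and lies in the new $Z$. Its velocity lies in the kernel of $\omega_{|Z}$, so it is still a trajectory. Let $J_\varsigma$ be the new Jacobi field which equals $J$ at $t_0$. Compare the equations (\ref{jacobi}) for $J_\varsigma$ and for the unperturbed field $\tilde J$. The terms with $\delta u_i$ drop out, because the $dh_i$ are unchanged along $\lambda^*$ and annihilate both fields. What remains is the hessian of the perturbation:
\[
\frac d{dt}\,\omega(\tilde J,J_\varsigma)=\pm2\varsigma\,u_0\,\langle\lambda^*,X\rangle\,dg(T\pi_QJ_\varsigma)\,dg(T\pi_Q\tilde J)\, .
\]
At $t_0$ we have $\omega(\tilde J,J)=\vartheta(\Lambda J)=0$. Therefore $\vartheta(\Lambda_\varsigma J)$ has a nonzero derivative at $\varsigma=0$. As $J$ is in the kernel of $\Lambda_0$ and $\vartheta$ annihilates its image, the rank of $\Lambda_\varsigma$ exceeds that of $\Lambda_0$ for small $\varsigma\neq0$.
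\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
The set of distributions having the stated property, including its last sentence, is open by definition. We prove that it is dense.

Any distribution can be approximated by one which is free at $q_0$ and belongs to the set of Theorem \ref{cjt}. Take the adapted chart of Lemma \ref{chart}, on a small ball inside $U$, and construct the reference trajectory. Then apply the perturbation of Lemma \ref{franks}. It does not affect the germ at $q_0$.

Let $\Phi$ follow the flow of (\ref{blow}) from $t_0$ to $\bar t$ and then return the $n-1$ position coordinates other than $t$. Its differential on $\JJ(\theta_0)$ is $\Lambda$, which is onto. So Proposition \ref{open} applies.

Now vary slightly the distribution, the base point and the final time $\bar t$, and use the nearby adapted chart given by Lemma \ref{chart}. This amounts to a small perturbation of the frame and of $\Phi$. By Proposition \ref{open}, the abnormal curves from the new base point reach every point whose coordinates lie in the product of a fixed interval around $\bar t$ with $\Omega$. They remain in the chart. As the charts are close to one another, all these sets contain a fixed nonempty open set $U_1$.
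\hfill\fbox{$\scriptstyle QED$}\medskip

\begin{corollary}
Let $k\geq2$ and $n\geq n_0(k)$.
\begin{enumerate}
\item For a residual set of distributions of rank $k$ on an $n$-dimensional manifold, $\Abn(q_0)$ has nonempty interior for every $q_0$ in an open and dense set.
\item There are constraints $\dot q^\alpha=\Psi^\alpha_a(q)\dot q^a$ of rank $k$ on $\R^n$, with polynomial $\Psi^\alpha_a$, whose restriction to a ball is bracket generating and violates the Sard conjecture.
\end{enumerate}
\end{corollary}

\begin{proof}
For 1, intersect the open and dense sets of Theorem \ref{main} over a countable dense set of base points, and take the union of the neighbourhoods $U_0$.

For 2, start from smooth constraints of this form which are bracket generating on the closure of a ball $U$. Perturb them into the set of Theorem \ref{main}, and approximate their coefficients by polynomials in the $C^\infty$ topology near $\overline U$. The abnormal curves lie in $U$, so the behaviour of the constraints elsewhere plays no role.
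\end{proof}

\begin{remark}
{\rm The curves we have constructed are smooth immersions for $t>0$. All the derivatives of $\xi$ with respect to $\theta$ are bounded, so the reparametrization $t=e^{-1/\tau}$ makes them $C^\infty$ up to the initial point. They therefore belong to the spaces of $C^2$ curves used in \cite{CLMM}.

For $k=2$, the condition $C_0\neq0$ implies that for $t>0$ they are regular abnormal extremals. By the theorem of Liu and Sussmann \cite{LS}, they are then locally length minimizing on $t>0$, for every sub-riemannian metric on $\D$.}
\end{remark}

\begin{remark}
{\rm The integer $n_0(k)$ given by the proof is very large, and we have not tried to reduce it. Some restriction on the dimension is necessary, in view of \cite{BPR}. The least dimension in which the Sard property fails on an open set of distributions remains unknown. We make no claim about abnormal curves which are globally minimizing.}
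\end{remark}

\end{document}
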